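# Classification of compact group actions on finite C\*-algebras and of strongly self-absorbing actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify tracially free actions of compact groups on stably finite classifiable C\*-algebras, up to conjugacy, by equivariant KK-theory and traces. It follows that all compact group actions of finite Rokhlin dimension on unital classifiable C\*-algebras are classified. For compact Lie groups we determine all strongly self-absorbing actions in the bootstrap class up to equivariant KK-equivalence. This settles the Izumi–Ohara conjecture for compact Lie groups: it holds for finite groups and fails in every positive dimension. For finite groups we obtain the complete list up to conjugacy.

## 1. Introduction

Throughout, $G$ is a second countable compact group. A C\*-algebra is *classifiable* if it is unital, simple, separable, nuclear, $\mathcal Z$-stable and satisfies the UCT.

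Gardella and Lupini [GL] point to two goals. One is to classify actions of finite Rokhlin dimension with commuting towers. The other is to list the strongly self-absorbing actions, which they describe as "far out of reach".

### Previous results

Gabe and Szabó [GS2] classified isometrically shift-absorbing $G$-actions on Kirchberg algebras by $KK^G$. By Izumi [I2], these include all faithful minimal actions whose fixed point algebra is Kirchberg.

In the stably finite case, the classification results I know for infinite compact groups assume either the Rokhlin property ([BSV], extending [I1]) or an inductive limit form of the action [HR]. A tracial Rokhlin property "with comparison" was introduced in [MP] and used for permanence results.

A recent preprint [X], whose text I could not consult, concerns the classification of amenable, strongly outer actions. It may contain Theorem A for finite $G$, and I claim no priority for that case.

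Let $\mathcal B_G$ be the equivariant bootstrap class. Izumi and Ohara [IO, Conjecture A] conjectured, in an equivalent formulation, that every strongly self-absorbing $D\in\mathcal B_G$ is unitally $KK^G$-equivalent to the localization of $\mathbb C$ at a multiplicative subset of the representation ring $R(G)$. They proved this for finite groups whose elements all have prime-power order, and rationally for $U(1)$ and $SU(2)$. Related results on tensor ideals in $\mathcal B_G$, for finite $G$, are in [DM].

### New results

Write $\|a\|_2=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$.

**Definition.** An action of $G$ on a classifiable $A$ with $T(A)\neq\emptyset$ is *tracially free* if the following hold.

* **(F1)** There are equivariant u.c.p. maps $\lambda_n:C(G)\to A$ that are asymptotically multiplicative and asymptotically central in $\|\cdot\|_2$.
* **(F2)** If $a,b\in A^G_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$, then $a\precsim b$ in $A^G$.

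This is a uniform 2-norm analogue of the property in [MP]. No assumption is made on the shape of $T(A)$ or on the induced action on it.

**Theorem A.** Tracially free actions of $G$ on $A$ and $B$ are conjugate if and only if there are an invertible $\kappa\in KK^G(A,B)$ and an equivariant affine homeomorphism $\gamma:T(B)\to T(A)$ such that
$$\kappa_*[1_A]=[1_B]\ \text{ in }K_0^G(B),\qquad \tau(\kappa_*x)=\gamma(\tau)(x)\quad(x\in K_0(A),\ \tau\in T(B)).$$

No equivariant bootstrap hypothesis is needed.

**Theorem B.** An action of finite Rokhlin dimension on a stably finite classifiable algebra is tracially free. The criterion of Theorem A classifies all $G$-actions of finite Rokhlin dimension on classifiable algebras, finite or infinite. Commuting towers are not required.

Call $U\subseteq\operatorname{Spec}R(G)$ *generization-closed* if $\mathfrak p\subseteq\mathfrak p'\in U$ implies $\mathfrak p\in U$.

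**Theorem C.** Let $G$ be a compact Lie group. The generization-closed subsets of $\operatorname{Spec}R(G)$ are in bijection with each of the following:

1. the unital $KK^G$-equivalence classes of strongly self-absorbing actions in $\mathcal B_G$;
2. the conjugacy classes of strongly self-absorbing, isometrically shift-absorbing actions on Kirchberg algebras that lie in $\mathcal B_G$.

The Izumi–Ohara conjecture holds for $G$ if and only if $G$ is finite.

**Theorem D.** Let $G$ be finite. Up to conjugacy, the faithful strongly self-absorbing actions in $\mathcal B_G$ are exactly:

* one action on a purely infinite algebra for each generization-closed $U\subseteq\operatorname{Spec}R(G)$;
* one action on a stably finite algebra for each such $U$ that contains the augmentation ideal.

Theorem A uses Schafhauser's trace-kernel method [Sc, CGSTW] and the excision technique of Matui and Sato [MS1]. Theorem C uses residue field objects in the style of Neeman and of [DS].

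## 2. Conventions and quoted theorems

A *morphism* is a unital equivariant \*-homomorphism. Kasparov products are written as compositions. For nonseparable $Y$, the group $KK^G(A,Y)$ is the colimit over separable invariant subalgebras of $Y$. An extension with separable nuclear quotient has an equivariant completely positive section, by Choi–Effros and averaging. It therefore gives long exact sequences in $KK^G$.

For a unital $G$-algebra $D$, let $Q=Q_D$ be the algebra of bounded sequences in $D$ with equicontinuous orbit maps, modulo null sequences. Then $Q^G=\ell^\infty(D^G)/c_0(D^G)$. Write $\iota_D:D\to Q_D$ for the constant embedding. For morphisms into $Q$, the relation $\sim$ means conjugacy by a unitary in $Q^G$.

If $D$ has traces, let $D^\infty$ be $\ell^\infty(D)$ modulo $\|\cdot\|_2$-null sequences, and let $\bar Q$ be the image of $Q$ in $D^\infty$. This gives an extension
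$$0\to J\to Q\xrightarrow{q}\bar Q\to0 .$$
Condition (F1) says that there is a morphism $C(G)\to\bar Q\cap D'$.

*Diagonalization* means the usual passage from approximate to exact solutions of countably many conditions in a sequence algebra. We apply it only to invariant elements and bounded equivariant maps, so equicontinuity is automatic. Applied to an invariant quasicentral approximate unit, it gives:

**(2.1)** If $E\subseteq Q$ is a separable invariant subalgebra, some positive contraction in $J^G\cap E'$ acts as a unit on $E\cap J$.

We use the following theorems.

**(Q1)** [GLN, CGSTW] Every isomorphism between the invariants $(K_*,[1],T,\text{pairing})$ of classifiable algebras is induced by an isomorphism of the algebras.

**(Q2)** [CETW, Theorem A and Proposition 2.1] Let $D$ be classifiable with traces, and let $C$ be unital, separable and nuclear. Every continuous affine map $T(D^\infty)\to T(C)$ is induced by a unital \*-homomorphism $C\to D^\infty$, unique up to unitary equivalence. For a separable C\*-subalgebra $S\subseteq D^\infty$, every unitary in $D^\infty\cap S'$ is $e^{ih}$ with $h=h^*\in D^\infty\cap S'$.

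In the next three statements, $A$ and $I$ are separable and Hilbert modules are countably generated.

**(Q3)** [K1] Let $A$ be unital and nuclear. Suppose it acts unitally on a Hilbert $I$-module $X$, and unitally and faithfully without nonzero compact operators on a separable Hilbert space $H$. Then there are isometries $X\to H\otimes I$ that intertwine the two representations asymptotically in norm.

**(Q4)** [K2, §7] Let $A$ be nuclear. If an equivariant extension of $A$ by $I$ has class zero in $KK_1^G(A,I)$, then it splits equivariantly after adding an equivariant representation of $A$ on some Hilbert $G$-$I$-module.

**(Q5)** [GS1] Let $\phi,\psi:A\to\mathcal L(Y)$ be equivariant representations on a Hilbert $G$-$I$-module with compact difference, and suppose $[\phi,\psi]=0$ in $KK^G(A,I)$. Then there are an equivariant representation $\vartheta$ on a module $X$ and invariant unitaries $u_n\in1+\mathcal K(Y\oplus X)$ with $\operatorname{Ad}u_n\circ(\phi\oplus\vartheta)\to\psi\oplus\vartheta$ pointwise.

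The unitaries in [GS1] are asymptotically invariant; averaging and polar decomposition make them invariant.

## 3. The tracial quotient

In Sections 3 and 4, $D$ carries a tracially free action.

The group acts on $C(G,Y)$ by left translation only. Thus the invariant elements are the constant functions. For a $G$-algebra $Y$, the formula $j(y)(g)=g^{-1}\cdot y$ defines an equivariant embedding $j:Y\to C(G,Y)$. In particular we have $j:\bar Q\to C(G,D^\infty)$.

**Lemma 3.1.** For each separable unital invariant $S\subseteq C(G,D^\infty)$ there is a morphism $\Theta:S\to\bar Q$ with $\Theta(j(x))=x$ whenever $j(x)\in S$.

*Proof.* Take a morphism $\lambda:C(G)\to\bar Q\cap D'$. Then $f\,j(d)\mapsto\lambda(f)d$ defines a morphism $C(G,D)\to\bar Q$. Lift it to equivariant u.c.p. maps $\Theta_k:C(G,D)\to D$. In $\|\cdot\|_2$, these maps are asymptotically multiplicative and $\Theta_kj(d)\to d$. Limit traces pull back to traces on $C(G,D)$, so
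$$\limsup_k\|\Theta_k(F)\|_2\le\sup_g\|F(g)\|_2 .$$

Lift $S$ to a separable unital invariant $\tilde S\subseteq C(G,\ell^\infty(D))$. Arrange that $\tilde S$ contains $j(\tilde x)$ for equicontinuous lifts $\tilde x$ of a countable dense subset of $j^{-1}(S)$.

For $F=(F_n)\in\tilde S$ put $\Theta(F)=(\Theta_{k(n)}(F_n))_n$. This sequence is equicontinuous, since each $\Theta_k$ is an equivariant contraction. If $k(n)$ grows fast enough, then $\Theta$ is multiplicative, kills the kernel of $\tilde S\to S$, and sends $j(\tilde x)$ to $x$. Each condition need only be arranged on a countable dense set. ∎

**Lemma 3.2.** Let $C$ be a unital separable nuclear $G$-algebra.

(a) Let $\chi:C\to\bar Q$ be equivariant and u.c.p., with $\tau\chi$ tracial for all $\tau\in T(D^\infty)$. Then there is a morphism $\Lambda:C\to\bar Q$ with $\tau\Lambda=\tau\chi$ for all such $\tau$.

(b) Let $\Lambda,\Lambda':C\to\bar Q$ be morphisms with $\tau\Lambda=\tau\Lambda'$ for all $\tau\in T(D^\infty)$. Then $\Lambda'=\operatorname{Ad}q(u)\circ\Lambda$ for a unitary $u\in Q^G$. If both maps restrict to $q\psi$ on a unital invariant subalgebra $C_0$, for a morphism $\psi:C_0\to Q$, then $u$ can be chosen to commute with $\psi(C_0)$.

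*Proof.* (a) By (Q2) there is a nonequivariant $\Lambda_0:C\to D^\infty$ with the prescribed traces. Define a morphism $\tilde\Lambda:C\to C(G,D^\infty)$ by $\tilde\Lambda(c)(g)=\Lambda_0(g^{-1}\cdot c)$.

Every value of $\tilde\Lambda(c)-j\chi(c)$ is killed by all traces. By Hahn–Banach and a partition of unity, this function lies in the closed span of commutators in $C(G,D^\infty)$. Choose $S$ large enough to witness this for all $c$, and put $\Lambda=\Theta\tilde\Lambda$.

(b) We may take $C_0=\mathbb C$ if none is given. By (Q2), $\Lambda'=\operatorname{Ad}e^{ih}\circ\Lambda$ with $h=h^*\in D^\infty\cap q\psi(C_0)'$. Regard $h$ as a constant function. It is invariant and commutes with $jq\psi(C_0)$, and $e^{ih}$ conjugates $j\Lambda$ to $j\Lambda'$.

Apply $\Theta$, and lift $\Theta(h)$ to a self-adjoint $\tilde h\in Q^G$. Take $f$ from (2.1) for $C^*(\tilde h,\psi(C_0))$. Then $u=\exp(i(1-f)\tilde h)$ works. ∎

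**Lemma 3.3.** Let $f\in J^G$ and $x\in Q^G$ be positive contractions, with $(q(x)-r)_+$ full in $\bar Q^G$ for all $r<1$. Let $E\subseteq Q$ be a separable invariant subalgebra. Then there is $t\in J^G$ with
$$t^*t=f,\qquad xt=t,\qquad\|yt\|\le\|q(y)\|\quad(y\in E).$$

*Proof.* Take $f'$ from (2.1) for $E$, and put $c=(1-f')x(1-f')$. Represent $f$ and $c$ by positive contractions $f_n,c_n\in D^G$, and fix $\varepsilon>0$.

Uniformly in $\tau\in T(D)$, the numbers $d_\tau((f_n-\varepsilon)_+)$ tend to zero. By fullness, the numbers $d_\tau((c_n-1+\varepsilon)_+)$ are eventually bounded away from zero. So for large $n$, (F2) gives $t_n\in D^G$ with $t_n^*t_n=(f_n-2\varepsilon)_+$ and $\|(1-c_n)t_n\|\le\varepsilon$.

Diagonalization gives $t$ with $t^*t=f$ and $ct=t$. Since $c\le1-f'$, we get $f't=0$, and then $xt=t$. Finally $(E\cap J)t=0$, which gives the norm inequality. ∎

## 4. Classification of lifts

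Let $A$ be a unital, simple, separable, nuclear, infinite-dimensional $G$-algebra, and let $\theta:A\to\bar Q$ be a morphism. Put $\mathcal E=q^{-1}(\theta(A))$ and $\pi=\theta^{-1}q:\mathcal E\to A$. A *lift* of $\theta$ is a morphism $\phi:A\to\mathcal E$ with $\pi\phi=\mathrm{id}$.

Let $E\subseteq\mathcal E$ be separable, unital and invariant, with $\pi(E)=A$, and put $I=E\cap J$. In this section a *module* is a countably generated Hilbert $G$-$I$-module $X$ with an equivariant representation $\vartheta$ of $A$. Define
$$\nu:E\to\mathcal L(I\oplus X)\oplus A,\qquad\nu(y)=(y\oplus\vartheta\pi(y),\ \pi(y)),$$
$$E_X=\nu(E)+\mathcal K(I\oplus X).$$
Thus $E_X$ is the extension of $A$ obtained by adding $\vartheta$ to $E$. The map $\nu:E\to E_X$ is a $KK^G$-equivalence, because $I$ is a full corner of $\mathcal K(I\oplus X)$.

The next lemma shows that such stabilizations can be carried out inside $\mathcal E$.

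**Lemma 4.1.** If $\vartheta$ is unital, there is a morphism $E_X\to\mathcal E$ over $A$ whose composition with $\nu$ is the inclusion of $E$.

*Proof.* We construct an equivariant linear map $b:X\to Q$ with
$$b(\xi)^*\,y\,b(\eta)=\langle\xi,\pi(y)\eta\rangle\qquad(y\in E,\ \xi,\eta\in X).\tag{4.1}$$
By Peter–Weyl and diagonalization, it suffices to satisfy an identity of this kind within $\varepsilon$, for $y$ in a finite set $F$ and $\xi,\eta$ in the unit ball of a finite-dimensional invariant subspace $W$.

*Step 1: $X=H\otimes I$, where $H$ is a separable unital covariant Hilbert space representation of $A$.* Let $f\in J^G$ be a positive contraction acting as a unit on $I$. It suffices to find an equivariant linear $s:H\to Q$ with
$$s(\xi)^*y\,s(\eta)=\langle\xi,\pi(y)\eta\rangle f,$$
for then $b(\xi\otimes z)=s(\xi)z$ satisfies (4.1).

Fix $W\subseteq H$, $F$ and $\varepsilon$, and a pure state $\rho$ of $A$. By the matrix form of Glimm's lemma [BO, §1.7] and Kadison transitivity, there is a linear map $d:W\to A$ such that $\rho(d(\xi)^*a\,d(\eta))$ approximates $\langle\xi,a\eta\rangle$ for $a$ in the compact set $G\cdot\pi(F)$. Excising $\rho$ [AAP] gives $e\in A_+$ of norm one such that, for these $a$,
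$$\|e\,d(\xi)^*a\,d(\eta)\,e-\langle\xi,a\eta\rangle e^2\|\le\varepsilon\|\xi\|\|\eta\|.$$

Define an equivariant linear map $v:W\to C(G,A)$ by $v(\xi)(g)=d(g^{-1}\xi)e$. Evaluating at each $g$ shows that
$$\|v(\xi)^*j(a)v(\eta)-\langle\xi,a\eta\rangle e^2\|\le\varepsilon\|\xi\|\|\eta\|\qquad(a\in\pi(F)),$$
where $e$ is now a constant function.

Lemma 3.1, applied to $C(G,\theta(A))$, gives a morphism $\Theta:C(G,A)\to\bar Q$ with $\Theta j=\theta$. It maps the simple algebra of constant functions unitally into $\bar Q^G$. Hence $(\Theta(e)-r)_+$ is full in $\bar Q^G$ for $r<1$.

Lift $\Theta(e)$ to a positive contraction $x\in Q^G$, and lift $\Theta v$ to an equivariant linear map $\tilde v:W\to Q$. Take $t$ from Lemma 3.3 for $f$, $x$ and $C^*(E,x,\tilde v(W))$. Put $s(\xi)=\tilde v(\xi)t$. For $y\in F$,
$$s(\xi)^*y\,s(\eta)-\langle\xi,\pi(y)\eta\rangle f=t^*\big(\tilde v(\xi)^*y\,\tilde v(\eta)-\langle\xi,\pi(y)\eta\rangle x^2\big)t ,$$
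and this has norm at most $\varepsilon\|\xi\|\|\eta\|$.

*Step 2: general $X$.* Fix a nonzero $H$ as in Step 1. By (Q3) there is an isometry $V:X\to H\otimes I$ that approximately intertwines the elements of $G\cdot\pi(F)$. The formula
$$(\tilde V\xi)(g)=g\cdot V(g^{-1}\xi)$$
defines an equivariant isometric map $X\to L^2(G)\otimes H\otimes I$ that approximately intertwines $\pi(F)$. Composing it with the map of Step 1 for $L^2(G)\otimes H$ gives (4.1) approximately.

*Step 3.* By (4.1), $b(X)\subseteq J$. Expanding $z^*z$ for the relevant differences $z$ shows that $b$ is right $I$-linear and that $y\,b(\xi)=b(\pi(y)\xi)$. In particular $I\,b(X)=0$.

So $b'(z,\xi)=z+b(\xi)$ defines a map $I\oplus X\to J$ that preserves inner products and satisfies $b'(\nu(y)\zeta)=y\,b'(\zeta)$. It induces an equivariant \*-homomorphism
$$\mu:\mathcal K(I\oplus X)\to J,\qquad\zeta\langle\zeta',\cdot\rangle\mapsto b'(\zeta)b'(\zeta')^* .$$
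We have $\mu(\nu(y)k)=y\mu(k)$, and $\mu\nu=\mathrm{id}$ on $I$. Since $\nu(E)\cap\mathcal K(I\oplus X)=\nu(I)$, the formula $\nu(y)+k\mapsto y+\mu(k)$ defines the required morphism. ∎

**Proposition 4.2.**

(a) If $\sigma\in KK^G(A,\mathcal E)$ satisfies $\pi\sigma=1$ and $\sigma_*[1]=[1]$, then $\sigma$ is the class of a lift.

(b) Lifts $\phi,\psi$ with the same class in $KK^G(A,\mathcal E)$ satisfy $\phi\sim\psi$.

*Proof.* (a) Choose $E$ so that $\sigma$ and both identities are realized in $E$. The extension $E\to A$ has a section in $KK^G$, so its class in $KK_1^G(A,I)$ is zero. By (Q4), some $E_X\to A$ has an equivariant splitting $s$. Neither $s$ nor $\vartheta$ need be unital yet.

The difference $\nu\sigma-[s]$ comes from $KK^G(A,I)$. Represent it by a Cuntz pair $(\vartheta_+,\vartheta_-)$ of equivariant representations, which is possible because $G$ is compact. Replace $\vartheta$ by $\vartheta\oplus\vartheta_-$ and $s$ by $s\oplus\vartheta_+$. Now $[s]=\nu\sigma$.

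The projections $s(1)$ and $\nu(1)$ have compact difference and the same class in $K_0^G(E_X)$. Since the extension splits, $[s(1),\nu(1)]=0$ in $K_0^G(I)$. Apply (Q5) with domain $\mathbb C$. It gives an invariant projection $p$ on a Hilbert $G$-$I$-module $Y$ such that $s(1)\oplus p$ and $\nu(1)\oplus p$ are conjugate by an invariant unitary in $1+\mathcal K$.

Enlarge $pY$ to $H\otimes pY$, where $H$ is the GNS space of an invariant state of $A$. Then $p$ becomes the unit of an equivariant representation of $A$. Add this representation to both $s$ and $\vartheta$, and conjugate $s$. We now have $s(1)=\nu(1)$, and still $[s]=\nu\sigma$.

Replacing $X$ by $\vartheta(1)X$ makes $\vartheta$ and $s$ unital. Composing $s$ with the morphism of Lemma 4.1 gives the lift.

(b) Choose $E$ containing both ranges, with $[\phi]=[\psi]$ in $KK^G(A,E)$. As $E\to A$ splits, $[\phi,\psi]=0$ in $KK^G(A,I)$. Take $X$, $\vartheta$ and $u_n$ from (Q5). The $u_n$ asymptotically commute with $1\oplus\vartheta(1)$, so after compression and polar decomposition we may assume that $\vartheta$ is unital.

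Then $u_n\in E_X^G$ and $\operatorname{Ad}u_n\circ\nu\phi\to\nu\psi$. Apply Lemma 4.1 and diagonalize. ∎

## 5. Proof of Theorem A

Necessity is clear. For sufficiency, let $\alpha$ and $\beta$ be the two actions. By (Q1) we may assume that:

* $A$ and $B$ have the same underlying algebra $A_0$;
* $\kappa$ induces the identity on $K_*(A_0)$;
* $\tau\alpha_g=\tau\beta_g$ for all $g\in G$ and $\tau\in T(A_0)$.

We construct a natural bijection between the $\sim$-classes of morphisms from $A$ and from $B$ into sequence algebras.

### Step 1. A common target

Let $\mathcal U$ be the universal UHF algebra, and put $N=C(G,A_0\otimes\mathcal U)$. Define
$$j_A(a)(g)=\alpha_{g^{-1}}(a)\otimes1,\qquad\mathbb E_A(F)=\int_G\alpha_g\big((\mathrm{id}\otimes\mathrm{tr})F(g)\big)\,dg,$$
and define $j_B$ and $\mathbb E_B$ in the same way using $\beta$. The maps $\mathbb E_A$ and $\mathbb E_B$ are equivariant u.c.p. left inverses of the morphisms $j_A$ and $j_B$.

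For $\tau\in T(A_0)$ we have $\tau\mathbb E_A=\tau\mathbb E_B$, and this is a trace on $N$. Let $\hat T$ be the set of these traces. An element of $\hat T$ is determined by its composition with $j_A$, and also by its composition with $j_B$.

### Step 2. A homotopy

For equivariant \*-homomorphisms $Y_0\to N\leftarrow Y_1$, let $Y_0\times_N^hY_1$ be the homotopy pullback. Its elements are pairs $(y_0,y_1)$ together with a path in $N$ joining their images. The constant paths form the ordinary pullback $Y_0\times_NY_1$.

Put $P=A\times_N^hB$. It is an extension of $A\oplus B$ by the suspension $\Sigma N$.

Frobenius reciprocity [MN, (19)] and the UCT give
$$KK_*^G(A,N)=KK_*(A_0,A_0\otimes\mathcal U)=\operatorname{Hom}_*(K_*(A_0),K_*(A_0)\otimes\mathbb Q).$$
Hence $j_B\kappa=[j_A]$. By exactness, there is $\sigma\in KK^G(A,P)$ whose components in $A$ and $B$ are $1$ and $\kappa$.

The element $\sigma_*[1]-[1]$ comes from $K_0^G(\Sigma N)=K_1(A_0)\otimes\mathbb Q$. This group is divisible, and $[1]\in K_0(A_0)$ has infinite order. So evaluation at $[1]$ maps $KK^G(A,\Sigma N)$ onto it. After correcting $\sigma$, we may assume $\sigma_*[1]=[1]$.

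The class $\sigma\kappa^{-1}\in KK^G(B,P)$ has the same properties with $A$ and $B$ interchanged.

### Step 3. Matched triples

Let $D$ be $A$ or $B$, and let $Q=Q_D$. For a morphism $\Lambda:N\to\bar Q$, put $E_\Lambda=N\times_{\bar Q}Q$. This is an extension of the separable nuclear algebra $N$ by $J$.

For any $Y\to N$, the inclusion $Y\times_NE_\Lambda\to Y\times_N^hE_\Lambda$ induces isomorphisms on $KK^G(A,-)$ and $KK^G(B,-)$. Indeed, both algebras are semisplit extensions of $Y$. On the ideals, the inclusion is the excision map from $J$ to the mapping cone of $E_\Lambda\to N$. We identify the corresponding groups.

Suppose $\phi:A\to Q$ and $\psi:B\to Q$ lift $\Lambda j_A$ and $\Lambda j_B$. They define morphisms from $A$ and $B$ to $E_\Lambda$ over $N$, and hence a morphism
$$\Xi:P\to E_\Lambda\times_N^hE_\Lambda .$$
Call $(\phi,\Lambda,\psi)$ *matched* if $\Xi\sigma$ comes from $KK^G(A,E_\Lambda)$ under the diagonal embedding. The condition is unchanged if $\sigma$ is replaced by $\sigma\kappa^{-1}$.

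**Claim.** Given $\Lambda$ and a lift $\psi$ of $\Lambda j_B$, there is a matched triple $(\phi,\Lambda,\psi)$, and $\phi$ is unique up to $\sim$. The same holds with $A$ and $B$ interchanged.

The algebra $A\times_NE_\Lambda$ is the algebra $\mathcal E$ of Section 4 for $\theta=\Lambda j_A$. The morphism $P\to A\times_N^hE_\Lambda$ induced by $\psi$ sends $\sigma$ to a class $\sigma_\psi\in KK^G(A,\mathcal E)$ with $\pi\sigma_\psi=1$ and $(\sigma_\psi)_*[1]=[1]$.

For any lift $\phi$, the difference $\sigma_\psi-[\phi]$ comes from a unique $z\in KK^G(A,J)$. The map $\mathcal E\to E_\Lambda\times_NE_\Lambda$ induced by $\phi$ sends $\sigma_\psi$ to $\Xi\sigma$, and sends $[\phi]$ to a diagonal class. By split exactness, $KK^G(A,E_\Lambda\times_NE_\Lambda)$ is the direct sum of the diagonal classes and $KK^G(A,J)$.

So the triple is matched if and only if $z=0$, that is, $[\phi]=\sigma_\psi$. Proposition 4.2 proves the claim.

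### Step 4. Partners

Call $\Lambda$ *balanced* if $\tau\Lambda\in\hat T$ for all $\tau\in T(D^\infty)$. Call the $\sim$-classes of $\phi$ and $\psi$ *partners* if some representatives occur in a matched triple with $\Lambda$ balanced.

Matched triples and balanced maps are preserved by composition with:

* inner automorphisms given by invariant unitaries;
* reparametrizations $r^*:(x_n)\mapsto(x_{r(n)})$, where $r(n)\to\infty$;
* the maps between $Q_A$ and $Q_B$ induced by morphisms between $A$ and $B$.

Indeed, each of these operations acts compatibly on the tracial sequence algebras, and so induces a morphism $E_\Lambda\to E_{\Lambda'}$ over $N$.

*Every morphism $\psi:B\to Q$ has a partner.* Lemma 3.2(a), applied to $q\psi\mathbb E_B$, gives a balanced $\Lambda$ such that $\Lambda j_B$ and $q\psi$ agree on traces. By Lemma 3.2(b) we may assume $\Lambda j_B=q\psi$. Now apply the claim.

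*The partner is unique.* Let $(\phi,\Lambda,\psi)$ and $(\phi',\Lambda',\psi')$ be matched and balanced, with $\psi\sim\psi'$. After conjugating one triple, $\psi=\psi'$. Being balanced, $\Lambda$ and $\Lambda'$ then agree on traces. By Lemma 3.2(b), a further conjugation that fixes $\psi$ makes $\Lambda=\Lambda'$. The claim gives $\phi\sim\phi'$.

Symmetrically, every morphism $A\to Q$ has a unique partner.

### Step 5. The conjugacy

Let $\phi:A\to Q_B$ be a partner of $\iota_B$. Since $r^*\iota_B=\iota_B$, uniqueness gives $r^*\phi\sim\phi$ for every reparametrization $r$.

We now use the standard reparametrization argument (cf. [CGSTW]). Represent $\phi$ by equivariant u.c.p. maps $\phi_n:A\to B$. Fix a finite set and a tolerance. For all large $m$ and $n$, the maps $\phi_m$ and $\phi_n$ are conjugate by a unitary of $B^G$ on that set within that tolerance. Otherwise two reparametrizations of $\phi$ would be inequivalent.

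Hence suitable conjugates of the $\phi_n$ converge pointwise to a morphism $\phi_0:A\to B$, and $\phi\sim\iota_B\phi_0$. In the same way, the partner of $\iota_A$ is represented by $\iota_A\psi_0$ for a morphism $\psi_0:B\to A$.

Apply the map $Q_A\to Q_B$ induced by $\phi_0$ to the partners $\iota_A$ and $\iota_A\psi_0$. We find that $\iota_B\phi_0\psi_0$ is a partner of $\iota_B\phi_0$. So is $\iota_B$. Therefore $\phi_0\psi_0$ is approximately unitarily equivalent to $\mathrm{id}_B$ through invariant unitaries. The same holds for $\psi_0\phi_0$ and $\mathrm{id}_A$.

Elliott's intertwining argument gives an isomorphism $A\to B$. It is a pointwise limit of equivariant maps, hence a conjugacy. ∎

## 6. Proof of Theorem B

Let $A$ be classifiable, with an action of Rokhlin dimension at most $d$. This means that there are equivariant c.p.c. order zero maps $\psi_0,\dots,\psi_d:C(G)\to Q_A\cap A'$ with $\sum_i\psi_i(1)=1$.

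The formula $\rho_i(f\,j(a))=\psi_i(f)a$ defines equivariant c.p.c. order zero $A$-bimodule maps $\rho_i:C(G,A)\to Q_A$. On constant functions they give order zero maps $A\to Q_A^G$ whose sum is the inclusion on $A^G$.

### The fixed point algebra

If $0\ne a\in A^G_+$, then $a$ is full in $A$. So $\rho_i(1)$ lies in the ideal of $Q_A^G$ generated by $\rho_i(a)$, and $\rho_i(a)\le a$. Summing over $i$ shows that $a$ is full in $A^G$. Thus $A^G$ is simple.

Given $\tau\in T(A^G)$, let $\tau_\omega$ be a corresponding limit trace on $Q_A^G$. Then $\sum_i\tau_\omega\rho_i$ is a tracial state on $A$ extending $\tau$.

A nonzero order zero map on a simple algebra is injective. So $A$ embeds linearly in an ultrapower of $A^G$, and $A^G$ is infinite-dimensional.

Finally, $A^G$ has finite nuclear dimension by [CETWW] and [GL]. It is therefore $\mathcal Z$-stable and has strict comparison [W]. If $A$ has traces, this proves (F2).

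### The infinite case

If $A$ has no traces, then $A$ and $A^G$ are Kirchberg algebras. The algebra $C(G,A)$ has no nontrivial invariant ideals, so some $\rho_i$ is injective. Hence the action is faithful.

If $x\in A$ commutes with $A^G$, then $\rho_i([j(x),a])=[x,\rho_i(a)]=0$ for every constant function $a$. So $x$ is central in $A$, hence scalar, and the action is minimal. By [I2] it is isometrically shift-absorbing, and [GS2] gives the classification.

### Condition (F1) in the finite case

Suppose $A$ has traces. Let $S$ be any separable invariant subalgebra of $\bar Q$ containing $A$, and put $m=2(d+1)$.

*Step 1. There are c.p.c. order zero maps $\chi_0,\dots,\chi_d:M_m\to\bar Q^G\cap S'$ with unital sum.*

By $\mathcal Z$-stability there are asymptotically central c.p.c. order zero maps $\mu_k:M_m\to A$ with $\|1-\mu_k(1)\|_2\to0$. The maps $q\rho_i\mu_k$ asymptotically commute with $A$. Their sum is asymptotically unital in uniform trace, because $\sum_i\tau q\rho_i$ is a tracial state on $A$ for each limit trace $\tau$. Diagonalize, and then reindex to commute with $S$.

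*Step 2. There is a unitary $w\in\bar Q^G\cap S'$ with $\tau(w^ly)=0$ for all $l\ne0$, all $y\in S$ and all limit traces $\tau$.*

Put $a=\sum_i\chi_i(e_{11})$, a positive contraction. Every tracial state $\tau$ on the algebra generated by the $\chi_i$ satisfies $\tau(a)=1/m$ and
$$\tau(a^2)\ge\sum_i\tau(\chi_i(e_{11})^2)=\frac1m\sum_i\tau(\chi_i(1)^2)\ge\frac1{m(d+1)}=\frac2{m^2}.$$
So $a$ has variance at least $1/m^2$. Using $\cos s\le1-s^2/4$ for $|s|\le1$, we get
$$|\tau(e^{\sqrt{-1}\,ta})|^2\le1-\frac{t^2}{2m^2}\qquad(|t|\le1).$$

Apply Step 1 repeatedly to obtain $n$ mutually commuting such algebras, with elements $a_1,\dots,a_n$. Put $w=\exp(\sqrt{-1}\,t\sum_ka_k)$. Extreme traces on the algebra they generate are factorial, hence multiplicative across the commuting subalgebras. So every tracial state on it satisfies
$$|\tau(w^l)|\le\Big(1-\frac{t^2}{2m^2}\Big)^{n/2}\qquad(0<|l|\le1/t).$$
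For a positive contraction $y\in S$ and a limit trace $\tau$, the same bound holds for the tracial functional $\tau(\,\cdot\,y)$. Take $t$ small, then $n$ large, and diagonalize.

*Step 3. There is an equivariant \*-homomorphism $\psi:C(G)\to\bar Q\cap S'$ with $\tau(\psi(1)y)=\tau(y)/(d+1)$ for all $y\in S$ and all limit traces $\tau$.*

After reindexing, regard the $\psi_i$ as maps into $\bar Q\cap S'$. Take $w$ from Step 2 for the algebra generated by $S$ and their ranges. By the structure theorem for order zero maps, $w$ and $\psi_i$ define an equivariant \*-homomorphism
$$\Psi_i:C_0(\mathbb T\times(0,1])\otimes C(G)\to\bar Q\cap S'.$$

Identify $\mathbb T$ with $\mathbb R/(d+1)\mathbb Z$. Choose continuous $k_i$ with $0\le k_i\le1$, supported in $\{(s,t):i<s<i+t\}$ and equal to $1$ where $i+\varepsilon\le s\le i+t-\varepsilon$. These sets lie over disjoint arcs of $\mathbb T$. Hence $\psi(f)=\sum_i\Psi_i(k_i\otimes f)$ is an equivariant c.p.c. order zero map.

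For $l=1,2$, the average of $k_i(s,t)^l$ over $s$ is within $2\varepsilon/(d+1)$ of $t/(d+1)$. Since $\sum_i\psi_i(1)=1$, Step 2 gives
$$\Big|\tau(\psi(1)^ly)-\frac{\tau(y)}{d+1}\Big|\le2\varepsilon\|y\|\qquad(l=1,2).$$
After diagonalization these become equalities. Then $\psi(1)$ is a projection, so $\psi$ is a \*-homomorphism.

*Step 4.* Apply Step 3 repeatedly, each time adding the earlier ranges to $S$. Call the resulting maps $\psi^{(k)}$, and put $p_k=\psi^{(k)}(1)$. Then
$$f\mapsto\sum_{k\le n}\psi^{(k)}(f)\prod_{l<k}(1-p_l)$$
is an equivariant \*-homomorphism into $\bar Q\cap A'$. Its unit has trace $1-(d/(d+1))^n$ in every limit trace. A final diagonalization gives (F1), and Theorem A applies. ∎

## 7. Supports in the bootstrap class

From now on $G$ is a compact Lie group.

The category $KK^G$ is tensor triangulated with countable direct sums, and its unit is $\mathbf 1=\mathbb C$ [MN]. The class $\mathcal B_G$ is the localizing subcategory generated by the algebras $\operatorname{Ind}_H^GM_n$, for closed subgroups $H$ acting on $M_n$. It is closed under tensor products and restriction [DEM].

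The ring $R=R(G)=KK^G(\mathbf 1,\mathbf 1)$ acts on every object. It is countable and noetherian, and each $R(H)$ is a finite $R$-module [Se].

For $r\in R$, let $\mathbf 1/r$ be the cone of $r$. Then $r^2$ acts as zero on $\mathbf 1/r$. Also, $Y\otimes\mathbf 1/r=0$ if and only if $r$ acts invertibly on $Y$. For a finite sequence $\underline r$, put $\mathbf 1/\underline r=\bigotimes_i\mathbf 1/r_i$.

For a multiplicative set $M\subseteq R$, let $\mathbf 1_M$ be the homotopy colimit of a sequence $\mathbf 1\to\mathbf 1\to\cdots$ in which each element of $M$ occurs infinitely often. Then $K_*^G(Y\otimes\mathbf 1_M)=M^{-1}K_*^G(Y)$. Write $\mathbf 1_{\mathfrak p}$ when $M=R\setminus\mathfrak p$.

A *point* is a pair $x=(L,\mathfrak r)$, where $L\le G$ is closed and abelian, and $\mathfrak r$ is a prime of $R(L)=\mathbb Z[\hat L]$ such that $\hat L$ embeds in the multiplicative group of the residue field. The point *lies over* the preimage of $\mathfrak r$ in $R$.

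Any prime $\mathfrak q$ of $R(H)$, with $H\le G$ closed and abelian, determines a point. Take $L$ to be the annihilator of $\{\chi\in\hat H:1-\chi\in\mathfrak q\}$, and $\mathfrak r$ the image of $\mathfrak q$. The kernel of $R(H)\to R(L)$ is contained in $\mathfrak q$, so $\mathfrak q$ is the preimage of $\mathfrak r$.

Embed $G$ in some $U(n)$. The flag manifold $U(n)/T$ is a finite $G$-CW complex. Its isotropy groups are abelian and fall into finitely many conjugacy classes, represented by $H_1,\dots,H_l$.

The next lemma is essentially due to Segal [Se].

**Lemma 7.1.** Over each prime of $R$ lies exactly one conjugacy class of points.

*Proof.* Every element of $G$ fixes a flag. So $R\to\prod_iR(H_i)$ is injective, and it is finite. Lying over gives existence.

Let $(L,\mathfrak r)$ and $(L',\mathfrak r')$ lie over $\mathfrak p$. Embed both residue fields in one field $\Bbbk$, compatibly on $R/\mathfrak p$. This gives injections $e:\hat L\to\Bbbk^\times$ and $e':\hat L'\to\Bbbk^\times$.

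Let $V$ be a representation of $G$, with weights $\chi_i$ on $L$ and $\chi_i'$ on $L'$. Both $\prod(1+e(\chi_i)z)$ and $\prod(1+e'(\chi_i')z)$ equal the image of $\sum_k[\Lambda^kV]z^k$. So the multisets $\{e(\chi_i)\}$ and $\{e'(\chi_i')\}$ coincide.

The subgroup of $\Bbbk^\times$ generated by the images of $e$ and $e'$ is finitely generated with cyclic torsion. So it admits an injective homomorphism $\omega$ into $\mathbb T$. By duality, $\omega e$ and $\omega e'$ are evaluations at topological generators $s\in L$ and $s'\in L'$.

All characters of $G$ agree at $s$ and $s'$, so after conjugation $s=s'$. Then $L=L'$ and $e=e'$, whence $\mathfrak r=\mathfrak r'$. ∎

For a point $x=(L,\mathfrak r)$ we have $\hat L\cong\mathbb Z^a\times\mathbb Z/m$, with $m\notin\mathfrak r$. So $O=R(L)_{\mathfrak r}$ is a regular local ring. Choose a regular system of parameters $\underline r$ in $R(L)$, and put
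$$k_x=\mathbf 1_{\mathfrak r}\otimes\mathbf 1/\underline r\in\mathcal B_L,\qquad Y(x)=\operatorname{Res}_LY\otimes k_x .$$
Then $K_*^L(k_x)$ is the residue field, in degree zero.

An element acting nilpotently on a nonzero object does not act invertibly. So if $k_x'$ comes from another choice of parameters, each of the conditions $Y\otimes k_x\ne0$ and $Y\otimes k_x'\ne0$ is equivalent to $Y\otimes k_x\otimes k_x'\ne0$. By Lemma 7.1 we may therefore define, for $Y\in\mathcal B_G$,
$$\operatorname{supp}Y=\{\mathfrak p: Y(x)\ne0\text{ for one, equivalently every, point }x\text{ over }\mathfrak p\}.$$
An element of $R$ acts nilpotently on $k_x$ if it lies in $\mathfrak p$, and invertibly otherwise. Hence
$$\operatorname{supp}\mathbf 1/r=\{\mathfrak p:r\in\mathfrak p\},\qquad\operatorname{supp}\mathbf 1_M=\{\mathfrak p:\mathfrak p\cap M=\emptyset\}.$$

**Lemma 7.2.** If $Y\ne0$, then $\operatorname{supp}Y\ne\emptyset$.

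*Proof.* The Dolbeault operator on $U(n)/T$ has equivariant index $1$, so $\mathbf 1$ is a retract of $C(U(n)/T)$. Also $Y\otimes C(G/H)=\operatorname{Ind}_H^G\operatorname{Res}_HY$. Induction over cells shows that $\operatorname{Res}_{H_i}Y\ne0$ for some $i$. So we may assume $G$ is abelian.

Among the sequences $\underline r$ with $Z=Y\otimes\mathbf 1/\underline r\ne0$, choose one for which the ideal $\mathfrak q=(\underline r)$ is maximal. Elements of $\mathfrak q$ act nilpotently on $Z$. By maximality, all other elements act invertibly. Thus $\mathfrak q$ is prime. Let $x=(L,\mathfrak r)$ be the point it determines.

Let $\chi_1,\dots,\chi_a$ generate the dual of $G/L$. Each $1-\chi_i$ lies in $\mathfrak q$, so $Z\otimes\bigotimes_i\mathbf 1/(1-\chi_i)\ne0$. By equivariant Bott periodicity, $\bigotimes_i\mathbf 1/(1-\chi_i)$ is $C(\mathbb T^a)$ up to suspension, where $G$ acts by translation through $(\chi_i)$. All isotropy groups of this action equal $L$. Hence $\operatorname{Res}_LZ\ne0$.

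On $\operatorname{Res}_LZ$, the ideal $\mathfrak r$ acts nilpotently and its complement acts invertibly. So $Z(x)\ne0$, and therefore $Y(x)\ne0$. ∎

**Lemma 7.3.** For $Y\in\mathcal B_G$, each $Y(x)$ is a direct sum of copies of $k_x$ and $\Sigma k_x$. Consequently
$$\operatorname{supp}(Y\otimes Y')=\operatorname{supp}Y\cap\operatorname{supp}Y'.$$

*Proof.* Call $Z\in\mathcal B_L$ *local* if $R(L)\setminus\mathfrak r$ acts invertibly on it. We first show that a local $Z$ with $K_*^L(Z)=0$ is zero. It suffices to check that $KK_*^L(-,Z)$ vanishes on the generators of $\mathcal B_L$.

Since $L$ is topologically cyclic, every action of $L$ on $M_n$ comes from a representation. Such an algebra is Morita equivalent to $\mathbf 1$. For a proper closed subgroup $H$, choose $1\ne\chi\in\hat L$ trivial on $H$. Then $1-\chi$ acts as zero on algebras induced from $H$, and invertibly on $Z$. This proves the assertion.

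Next put $C_i=\mathbf 1_{\mathfrak r}\otimes\mathbf 1/r_i$. Its $K$-theory is $O/r_i$, in degree zero. For local $Z$, the Milnor sequence gives $KK_*^L(\mathbf 1_{\mathfrak r},Z)=K_*^L(Z)$. The triangle defining $C_i$ then shows that $KK^L(C_i,C_i)$ embeds in $O/r_i$. So $r_i$ acts as zero on $C_i$, and the map $C_i\to C_i\otimes C_i$ induced by $\mathbf 1\to C_i$ has a left inverse.

Tensoring over $i$, we see that $\mathfrak r$ acts as zero on $k_x$. We also see that $k_x\otimes\mathbf 1\to k_x\otimes k_x$ has a left inverse $\mu$.

Thus $K_*^L(Y(x))$ is a vector space over the residue field. Each homogeneous class $y:\Sigma^\epsilon\mathbf 1\to Y(x)$ extends to
$$(1\otimes\mu)(y\otimes1):\Sigma^\epsilon k_x\to Y(x).$$
Sum these maps over a homogeneous basis. The result is an isomorphism on $K_*^L$ between local objects, so its cone is zero.

The formula for supports follows from $(Y\otimes Y')(x)=\operatorname{Res}_LY\otimes Y'(x)$. ∎

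An *idempotent* in $\mathcal B_G$ is an arrow $u:\mathbf 1\to D$ such that $1\otimes u:D\to D\otimes D$ is invertible. Equivalently, $D\otimes F=0$, where $F$ is the fibre of $u$. By Lemmas 7.2 and 7.3, this holds if and only if, at each point $x$, either $D(x)=0$ or $u(x)$ is invertible. In that case $\operatorname{supp}F$ is the complement of $\operatorname{supp}D$.

**Proposition 7.4.** Support is a bijection from isomorphism classes of idempotents in $\mathcal B_G$ onto the generization-closed subsets of $\operatorname{Spec}R$. Every idempotent is represented by the unit map of a unital nuclear $G$-algebra.

*Proof.* *Injectivity.* If $D$ and $D'$ have the same support, then $D\otimes F'=0=F\otimes D'$. So $D\to D\otimes D'\leftarrow D'$ are isomorphisms compatible with the units.

*Supports are generization-closed.* Suppose not. Then there are primes $\mathfrak p\subsetneq\mathfrak p'$, with none in between, such that $\mathfrak p\in\operatorname{supp}F$ and $\mathfrak p'\in\operatorname{supp}D$. Let $\underline r$ generate $\mathfrak p$, put $Z=\mathbf 1_{\mathfrak p'}\otimes\mathbf 1/\underline r$, and pick $s\in\mathfrak p'\setminus\mathfrak p$.

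The objects $Z\otimes F$ and $Z\otimes D$ have supports $\{\mathfrak p\}$ and $\{\mathfrak p'\}$. By Lemmas 7.2 and 7.3, $s$ acts invertibly on the first, and inverting $s$ kills the second. Consider the exact sequence
$$K_*^G(Z\otimes F)\to K_*^G(Z)\to K_*^G(Z\otimes D).$$
The middle term is finitely generated over $R_{\mathfrak p'}$. The image of the first map is $s$-divisible, hence zero by Nakayama's lemma. So $K_*^G(Z)$ is $s$-power torsion, and $K_*^G(\mathbf 1/\underline r)_{\mathfrak p}=0$.

However, an element of $\mathfrak p$ cannot act surjectively on a nonzero finitely generated $R_{\mathfrak p}$-module. Induction on the length of $\underline r$ therefore gives $K_*^G(\mathbf 1/\underline r)_{\mathfrak p}\ne0$, a contradiction.

*Realization.* Each $\mathbf 1\to\mathbf 1_M$ is represented by a unital nuclear model [IO, §3]. This realizes the basic open sets $\{\mathfrak p:r\notin\mathfrak p\}$.

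For unital models $D_0$ and $D_1$, form the join
$$D_0*D_1=\{f\in C([0,1],D_0\otimes D_1):f(0)\in D_0\otimes1,\ f(1)\in1\otimes D_1\}.$$
It is the homotopy pullback of $D_0\to D_0\otimes D_1\leftarrow D_1$. At a point $x$, it vanishes if both $D_i(x)$ vanish, and otherwise its unit map is invertible. So it is an idempotent whose support is the union of the two supports.

An infinite tensor product of unital models is the homotopy colimit of the finite ones [MN, §2.4], since slice maps by invariant states make the system admissible. Checking at each point shows that it is an idempotent whose support is the intersection of the supports.

Since $R$ is countable and noetherian, it has countably many primes. So a generization-closed set is a countable intersection of open sets, each a finite union of basic ones. ∎

## 8. Strongly self-absorbing actions

Recall that a separable unital $G$-algebra $D\neq\mathbb C$ is *strongly self-absorbing* if $\mathrm{id}\otimes1:D\to D\otimes D$ is approximately unitarily equivalent, through invariant unitaries, to an equivariant isomorphism.

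### Proof of Theorem C

Let $D\in\mathcal B_G$ be strongly self-absorbing. Then $\mathrm{id}\otimes1$ induces an isomorphism on $K_*^L$ for every closed $L\le G$. Its cone $Y$ therefore has $K_*^L(Y(x))=0$ at every point. By Lemmas 7.3 and 7.2, $Y=0$. So $D$ is an idempotent.

Conversely, take a unital nuclear model of an idempotent. By [GS2, Theorem D] it embeds, through a $KK^G$-equivalence, in a Kirchberg algebra with an isometrically shift-absorbing action. Cutting down by the image of the unit gives a unital model $D$ of this kind.

For such actions, [GS2, §§5–6] gives two facts:

* unit-preserving $KK^G$-equivalences lift to conjugacies;
* morphisms with the same $KK^G$-class are approximately unitarily equivalent through invariant unitaries.

Applied to $D\to D\otimes D$, they show that $D$ is strongly self-absorbing. Together with Proposition 7.4, this proves both bijections.

The Izumi–Ohara conjecture for $G$ now says that every generization-closed set has the form $\{\mathfrak p:\mathfrak p\cap M=\emptyset\}$.

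*Suppose $G$ is finite.* It suffices to show that every closed $V\subseteq\operatorname{Spec}R$ is the zero set of a single element. The normalization $\tilde R$ is a finite product of rings of integers, and $n\tilde R\subseteq R$ for some $n\ge1$. By finiteness of class numbers, the preimage of $V$ is the zero set of some $a\in\tilde R$.

After replacing $a$ by a power, we may assume it is idempotent in the finite ring $\tilde R/n\tilde R$. The finite subring $R/n\tilde R$ contains an idempotent that vanishes exactly at those of its primes lying in $V$. These two idempotents have the same zero set in $\operatorname{Spec}(\tilde R/n\tilde R)$, so they are equal. Hence $a\in R$, and its zero set is $V$.

*Suppose $\dim G>0$.* Then $G$ contains a circle, whose representation ring has Krull dimension two and is finite over $R$. So $R$ has a maximal ideal $\mathfrak m$ of height at least two. The complement of $\{\mathfrak m\}$ is generization-closed. If it had the conjectured form, some element of $R$ would vanish only at $\mathfrak m$. This contradicts Krull's principal ideal theorem. ∎

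**Example.** Let $G=\mathbb T$, so that $R=\mathbb Z[t^{\pm1}]$. The trivial action on $M_{2^\infty}$ inverts $2$, and the gauge action inverts $1+t$. The support of their join omits exactly the maximal ideal $(2,1+t)$. By Mayer–Vietoris, its Kirchberg model is a strongly self-absorbing circle action on $M_{2^\infty}\otimes\mathcal O_\infty$ with
$$K_0^{\mathbb T}=R,\qquad K_1^{\mathbb T}=R\big[\tfrac12,\tfrac1{1+t}\big]\big/\big(R[\tfrac12]+R[\tfrac1{1+t}]\big)\ne0 .$$

### Proof of Theorem D

Let $G$ be finite, and let $D\in\mathcal B_G$ be faithful and strongly self-absorbing. The underlying algebra is strongly self-absorbing and satisfies the UCT. So it is classifiable and has at most one trace.

Moreover $D\cong D^{\otimes\infty}$ equivariantly [Sz]. Hence each $g\ne1$ moves some central sequence, in norm and also in 2-norm if $D$ has a trace. So the action is outer, and in the tracial case it is outer on the GNS factor.

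If $D$ has no trace, outerness implies isometric shift-absorption [GS2], and Theorem C applies.

For the tracial case, note that an action of $G$ on a monotracial classifiable algebra is tracially free whenever it is outer on the GNS factor. Indeed, (F1) follows from Jones's theorem [J]. The crossed product is simple, monotracial and $\mathcal Z$-stable [MS2]. The fixed point algebra is a corner of it, which gives (F2).

*Uniqueness.* Let $D$ and $D'$ be tracial with the same support. Then $D\to D\otimes D'\leftarrow D'$ are trace-preserving morphisms and $KK^G$-equivalences. Theorem A gives conjugacies $D\cong D\otimes D'\cong D'$.

*Necessity of the support condition.* If $D$ has a trace, then $K_0(D)\otimes\mathbb Q\ne0$. So $D$ does not vanish at the point $(\{1\},(0))$, which lies over the augmentation ideal.

*Existence.* Let $U$ contain the augmentation ideal. By Theorem C, $U=\operatorname{supp}\mathbf 1_M$ for some $M$. Every element of $M$ has nonzero dimension, and after squaring we may assume these dimensions are positive.

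Let $Z=\mathcal Z^{\otimes G}$ with the permutation action, which is outer on the GNS factor. Its unit map is a $KK^G$-equivalence [CEKN]. Thus $K_0(Z^G)=R$, strictly ordered by dimension. So each $r\in M$ is the class of a projection $p_r\in M_{n_r}(Z^G)$. Put
$$D=\bigotimes_{r\in M}\big(p_rM_{n_r}(Z)p_r\big)^{\otimes\infty}.$$
Then $D$ is classifiable, monotracial and tracially free. It represents $\mathbf 1\to\mathbf 1_M$, and $D\cong D^{\otimes\infty}$. By [Sz, §3], it remains to show that the two factor embeddings $\phi,\psi:D\to Q_{D\otimes D}$ satisfy $\phi\sim\psi$.

By Lemma 3.2(b) we may assume $q\phi=q\psi$. The pair then defines a class $y\in KK^G(D,I)$ for some separable invariant $I\subseteq J$. Since $\phi(1)=\psi(1)$, we have $yu=0$, where $u:\mathbf 1\to D$ is the unit map.

As $u\otimes1_D$ is invertible, it follows that $y\otimes1_D=0$. Hence
$$(1_I\otimes u)\,y=(y\otimes1_D)(1_D\otimes u)=0\quad\text{in }KK^G(D,I\otimes D).$$
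Tensor factors far out in $D\otimes D\cong D^{\otimes\infty}$ give a morphism $D\to Q_{D\otimes D}\cap I'$. So the inclusion $I\to J$ factors through $I\to I\otimes D$, and $y$ vanishes in $KK^G(D,J)$. Proposition 4.2(b) gives $\phi\sim\psi$. ∎

**Scope.** For $\dim G>0$, the uniqueness argument above shows that tracially free strongly self-absorbing actions in $\mathcal B_G$ are determined up to conjugacy by their supports. We do not determine which supports occur among them. Actions with nonsimple fixed point algebra are classified here only up to $KK^G$-equivalence.
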